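# Minimal anabelian quotients of the Galois groups of number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a number field $K$ is determined by the Galois group of the compositum of its Galois extensions whose degree is a product of at most four primes, and that four cannot be replaced by three. The metabelian extensions of degree dividing $2p^3$, with $p$ prime, already suffice. We also determine the varieties of groups $\mathfrak V$ containing all abelian groups whose maximal pro-$\mathfrak V$ Galois groups satisfy the Neukirch–Uchida theorem on cyclic extensions of prime degree. They are the varieties which contain a wreath product $C_q\wr\mathbb Z$ or a member of one of two explicit families of virtually nilpotent groups. These results sharpen the $m$-step solvable theorems of Saïdi and Tamagawa.

**Contents**

- §0. Introduction/Main results
- §1. The local theory
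  - 1.1. Local and global classes
  - 1.2. Recovering primes from cup products
  - 1.3. Correspondence of primes
- §2. Proof of Theorem 1
- §3. Proof of Theorem 2
- §4. Proof of Theorem 3

## §0. Introduction/Main results

Let $K,L\subset\overline{\mathbb Q}$ be number fields with absolute Galois groups $G_K,G_L$. By [Neukirch] and [Uchida], every isomorphism $G_K\to G_L$ is conjugation by a unique automorphism of $\overline{\mathbb Q}$ taking $K$ to $L$.

Write $K_m$ for the maximal $m$-step solvable extension of $K$, and $G_K^m$ for its Galois group. Saïdi and Tamagawa showed that $G_K^3$ determines $K$, and that $G_K^{m+3}$ determines $K_m/K$ functorially ([Saïdi-Tamagawa], Theorems 1 and 2). On the other hand, the maximal quotient of $G_K$ of nilpotency class two does not determine $K$ ([Koymans-Pagano]). This leaves the following problem.

*Where, between these quotients, does the Neukirch–Uchida theorem begin to hold?*

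We answer this for two ways of measuring a quotient: by the orders of the finite groups from which it is built, and by the laws it satisfies.

Let $\tau:\mathrm{Gal}(\Omega_K/K)\to\mathrm{Gal}(\Omega_L/L)$ be an isomorphism, where $\Omega_K$ and $\Omega_L$ contain all cyclic extensions of prime degree of $K$ and $L$, respectively. Then $\tau$ induces a bijection $F\mapsto F'$ between these cyclic extensions. We say that a field isomorphism $\sigma:K\to L$ **underlies** $\tau$ if $F'=\tilde\sigma(F)$ for all such $F$, where $\tilde\sigma$ is any extension of $\sigma$ to $\overline{\mathbb Q}$.

Let $K^{\langle n\rangle}$ be the compositum of the Galois extensions of $K$ whose degree has at most $n$ prime factors, counted with multiplicity. Let $K^\flat\subset K^{\langle4\rangle}\cap K_2$ be the compositum of the metabelian extensions whose degree divides $2p^3$ for some prime $p$.

**Theorem 1.** *(i) Every isomorphism $\mathrm{Gal}(K^\flat/K)\to\mathrm{Gal}(L^\flat/L)$ has a unique underlying field isomorphism $K\to L$. In particular, $\mathrm{Gal}(K^{\langle4\rangle}/K)$ determines $K$.*

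*(ii) For $K=\mathbb Q(\sqrt{-11})$ and $L=\mathbb Q(\sqrt{-19})$, one has $\mathrm{Gal}(K^{\langle3\rangle}/K)\simeq\mathrm{Gal}(L^{\langle3\rangle}/L)$.*

The group $\mathrm{Gal}(K^\flat/K)$ can be read off from any larger quotient of $G_K$. Thus (i) also applies to $G_K^2$, as asked in Question 1 of [Saïdi-Tamagawa]. But $\mathrm{Gal}(K^\flat/K)$ is much smaller than $G_K^2$. Its squares generate a nilpotent group of class at most two, and each of its Sylow subgroups has finite exponent.

For a commutative ring $R$, let $U(R)$ be the Heisenberg group $R^3$, with product
$$(x,y,z)(x_1,y_1,z_1)=(x+x_1,\ y+y_1,\ z+z_1+xy_1).$$
Let $q$ be a prime, $\zeta=\zeta_q$ a primitive $q$-th root of unity, and $R$ a $\mathbb Z[\zeta]$-algebra. Define two semidirect products of $U(R)$ by the cyclic group $C_q$, in which a generator acts as follows:
$$J_q(R):\ (x,y,z)\mapsto(\zeta x,y,\zeta z),\qquad H_q(R):\ (x,y,z)\mapsto(\zeta x,\zeta^{-1}y,z).$$
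Set $J_q=J_q(\mathbb Z[\zeta])$ and $H_q=H_q(\mathbb Z[\zeta])$.

A variety $\mathfrak V$ is a class of groups defined by laws. We write $G_K^{\mathfrak V}$ for the maximal pro-$\mathfrak V$ quotient of $G_K$.

**Theorem 2.** *Let $\mathfrak V$ be a variety containing all abelian groups. The following are equivalent.*

*(i) For all number fields $K,L$, every isomorphism $G_K^{\mathfrak V}\to G_L^{\mathfrak V}$ has a unique underlying field isomorphism.*

*(ii) For some prime $q$, the variety $\mathfrak V$ contains $C_q\wr\mathbb Z$, $J_q$ or $H_q$.*

Finally, we recover $K_m/K$. Let $K_m^\flat$ be the union of the fields $F^\flat$ over the finite subextensions $F$ of $K_m/K$. For a prime $l$, let $K_m^{(l)}$ be the maximal abelian extension of $K_m$ of exponent $l$.

**Theorem 3.** *Let $(\Omega_K,\Omega_L)$ be either $(K_m^\flat,L_m^\flat)$ with $m\ge0$, or $(K_m^{(l)},L_m^{(l)})$ with $m\ge2$. Let $\tau:\mathrm{Gal}(\Omega_K/K)\to\mathrm{Gal}(\Omega_L/L)$ be an isomorphism, inducing $\tau_m:G_K^m\to G_L^m$. Then $\tau_m$ is conjugation by a field isomorphism $K_m\to L_m$, which is unique if $m\geq 2$.*

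The main new point is a local theory which uses no infinite cyclotomic tower. Cup products modulo $p$ detect the primes $v$ with $p\mid Nv-1$. In a nilpotent quotient, nothing links the primes detected for different $p$. Twisting the cup products by characters of a fixed order $q$ attaches to each such prime its decomposition group in $G_K^{\rm ab}/q$. This label does not depend on $p$, so $Nv-1$ can be assembled from its prime factors. For Theorem 1 we use $Nv+1$ in the same way.

**Questions.** 1) When condition (ii) of Theorem 2 fails, we construct automorphisms with no underlying field automorphism. We do not construct non-isomorphic fields with isomorphic groups. Do such fields always exist? For nilpotent varieties of class at least three, this is a form of Question 2 of [Koymans-Pagano].

2) What happens for varieties of finite exponent, which Theorem 2 does not cover?

**Relation to other works.**

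- Mao lowered $m+3$ to $m+2$ for $m\ge1$ ([Mao], Corollary 3.3), and also treated homomorphisms. Our fields satisfy $K_m^\flat\subset K_{m+2}$ and $K_m^{(l)}\subset K_{m+1}$. Quotients of unbounded derived length are studied in [Karshon-Shusterman] and [Shimizu].
- For $p=2$ and trivial characters, recovering primes from cup products belongs to the theory of Witt equivalence ([Szymiczek]). The use of Brauer groups in Proposition 1.10 follows [Neukirch] and [Saïdi-Tamagawa].
- Proposition 2.2 is a variant of results in [Cornelissen et al.], [Smit], [Solomatin] and [Hoshi]. We give a proof because we control residue characteristics only on a set of positive density. The gluing in §4 is as in [Mao].
- Theorem 1(ii) is deduced from the examples of [Koymans-Pagano]. The role of $C_q\wr\mathbb Z$ in Lemma 3.1 is known from [Groves] and [Burns-Medvedev]. That lemma uses the classification of finite simple groups, through [Jones]. It is needed only for (i)$\Rightarrow$(ii) in Theorem 2.

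### Notations

- Homomorphisms of profinite groups are continuous. "Almost all" means all but finitely many.
- We write $\Gamma_K=G_K^{\rm ab}$. For a prime $v$ of $K$, possibly archimedean, $D_v\subset\Gamma_K$ is the decomposition group, and $D_{v,p}$ is its image in $\Gamma_K/p$.
- $Nv$ is the norm of a finite prime $v$, and $P_p(K)=\{v: Nv\equiv1 \bmod p\}$.
- When a prime number $p$ is fixed, $\omega$ is the cyclotomic character modulo $p$, and $k$ is a finite field of characteristic $p$. For $\alpha:G_K\to k^\times$, set $H^i(K,\alpha)=H^i(G_K,k(\alpha))$.
- A subscript $v$ on a character or a class denotes restriction to a chosen decomposition group at $v$.
- Given $\tau$, we write $\psi'$, $x'$, $F'$ for the character, class or field over $L$ corresponding to $\psi$, $x$, $F$.

## §1. The local theory

### 1.1. Local and global classes

Let $M$ be a finite $G_K$-module with Cartier dual $M^*$. Let $S$ be a possibly infinite set of primes containing the archimedean primes, those dividing $|M|$, and those ramified in $M$. Poitou–Tate duality states that the images of $H^1(G_{K,S},M)$ and $H^1(G_{K,S},M^*)$ in the restricted products of local cohomology over $S$ are exact annihilators of each other ([NSW], (8.6.10)).

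**Lemma 1.1.** *Let $\alpha:G_K\to k^\times$ be a character and $S$ a finite set of primes.*

*(i) A class in $H^1(K,\alpha)$ vanishing at almost all primes is zero. The map $H^2(K,\alpha)\to\bigoplus_vH^2(K_v,\alpha)$ is injective.*

*(ii) The map $H^1(K,\alpha)\to\prod_{v\in S}H^1(K_v,\alpha)$ is surjective.*

*(iii) Assertion (ii) holds for any finite module $M$, provided that the primes in $S$ are finite and unramified in $M^*$.*

*Proof.* (i) The field cut out by $\alpha$ and $\omega$ has degree prime to $p$, so restriction to it is injective. Over that field, apply Chebotarev's theorem and the Hasse principle for the Brauer group.

(ii), (iii) By duality, it suffices to show that a class $z\in H^1(K,M^*)$ vanishing outside $S$ also vanishes on $S$. For $M=k(\alpha)$ this follows from (i). In general, Chebotarev's theorem shows that $z$ is inflated from the image of $G_K$ in $\mathrm{Aut}(M^*)$, and that it vanishes on every cyclic subgroup of that image. The decomposition groups of unramified primes are cyclic. ∎

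By (ii), the group $D_{v,p}$ is dual to $H^1(K_v,\mathbb F_p)$, and *the sum of the $D_{v,p}$ in $\Gamma_K/p$ is direct*. For finite $v$, local class field theory gives
$$\dim D_{v,p}=1+[\omega_v=1]+\begin{cases}[K_v:\mathbb Q_p]&v\mid p,\\0&v\nmid p,\end{cases}\tag{1.1}$$
where $[\omega_v=1]$ is $1$ if $\omega_v$ is trivial and $0$ otherwise. In particular, a finite prime $v$ is determined by $D_{v,p}$ for any one $p$.

**Lemma 1.2.** *Let $\psi:G_K\to\{\pm1\}$ be a character, trivial if $p=2$. Let $v\nmid p$ be a finite prime with $\psi_v\equiv\omega_v \bmod p$, and put $\epsilon=\psi(\mathrm{Frob}_v)$. Then $p^n\mid Nv-\epsilon$ if and only if*
$$H^1(K,\mathbb Z/p^n(\psi))\to H^1(K_v,\mathbb F_p(\psi))$$
*is surjective.*

*Proof.* By Lemma 1.1(iii), we may replace $K$ by $K_v$ in the source. For $M=\mathbb Z/p^n(\psi)$, restriction to inertia gives an exact sequence, compatible with reduction modulo $p$,
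$$0\to M/(\epsilon-1)M\to H^1(K_v,M)\to M[Nv-\epsilon]\to0 .$$
Reduction is surjective on the left-hand terms. It is surjective on the right-hand terms exactly when $p^n\mid Nv-\epsilon$. ∎

### 1.2. Recovering primes from cup products

Fix characters $\alpha,\beta:G_K\to k^\times$. Set
$$\gamma=\omega\alpha^{-1}\beta^{-1},\qquad X=H^1(K,\alpha),\qquad Y=H^1(K,\beta).$$
Fix a primitive $p$-th root of unity. If $\gamma_v=1$, the local invariant gives a $k$-linear map $\mathrm{inv}_v:H^2(K,\alpha\beta)\to k$. If $\gamma_v\ne1$, then $H^2(K_v,\alpha\beta)=0$, and we set $\mathrm{inv}_v=0$. Put
$$b_v(x,y)=\mathrm{inv}_v(x\cup y),\qquad \Sigma_K(\alpha,\beta)=\{v:\ \gamma_v=1,\ H^1(K_v,\alpha)\ne0\}.$$
By local duality, for $v\in\Sigma_K(\alpha,\beta)$ the form $b_v$ comes from a perfect pairing between $H^1(K_v,\alpha)$ and $H^1(K_v,\beta)$. For other $v$ it is zero.

**Lemma 1.3.** *Let $\lambda:H^2(K,\alpha\beta)\to k$ be linear, and assume that the form $\lambda(x\cup y)$ on $X\times Y$ has finite rank. Then $\lambda=\sum_vc_v\,\mathrm{inv}_v$, with $c_v\in k$ and $c_v=0$ for almost all $v\in\Sigma_K(\alpha,\beta)$.*

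*Proof.* By Lemma 1.1(i), we can write $\lambda=\sum c_v\,\mathrm{inv}_v$ as a possibly infinite sum, with $c_v=0$ when $\gamma_v\neq1$. Let $X_0\subset X$ be the left radical of the form. It has finite codimension, hence infinite dimension by Lemma 1.1(ii).

For $x\in X_0$, the family $(c_vx_v)_v$ is orthogonal to $Y$. By duality and Lemma 1.1(i), there is a unique $x^*\in H^1(K,\alpha\gamma)$ with $x^*_v=c_vx_v$ for all $v$. The map $x\mapsto x^*$ is linear.

Let $F$ be the field cut out by $\alpha,\beta,\omega$. On $G_F$, the classes $x$ and $x^*$ are homomorphisms to $k$. Conjugation by $G_K$ acts on them through $\alpha$ and $\alpha\gamma$, respectively. If $x$ vanishes on a Frobenius element at a prime split completely in $F$, then so does $x^*$. Hence, by Chebotarev's theorem, $x(g)=0$ implies $x^*(g)=0$ for every $g\in G_F$.

Define linear forms $e(g):x\mapsto x(g)$ and $e^*(g):x\mapsto x^*(g)$ on $X_0$. We have shown that $e^*(g)=c(g)e(g)$ for some $c(g)\in k$. Both $e$ and $e^*$ are additive in $g$. Therefore $c(g)=c(gh)=c(h)$ whenever $e(g),e(h)$ are linearly independent.

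Restriction to $F$ is injective, so the $e(g)$ span a space of dimension at least two. It follows that $e^*=ce$ for a constant $c$. Thus $x^*=cx$ on $G_F$ for all $x\in X_0$.

If $c\ne0$, comparison of the conjugation actions gives $\gamma=1$. Then $\sum\mathrm{inv}_v=0$, and we may replace each $c_v$ by $c_v-c$. So we may assume that $x^*=0$ for all $x\in X_0$.

Now if $c_v\ne0$, the map $X\to H^1(K_v,\alpha)$ factors through $X/X_0$. By Lemma 1.1(ii), this happens for at most $\dim X/X_0$ primes in $\Sigma_K(\alpha,\beta)$. ∎

**Proposition 1.4.** *Let $\alpha',\beta':G_L\to k^\times$ be characters. Let $x\mapsto x'$ and $y\mapsto y'$ be $k$-linear isomorphisms $X\to H^1(L,\alpha')$ and $Y\to H^1(L,\beta')$ such that*
$$\textstyle\sum_i x_i\cup y_i=0\iff\sum_i x_i'\cup y_i'=0.\tag{1.2}$$
*Then there is a bijection $v\mapsto w$ from $\Sigma_K(\alpha,\beta)$ to $\Sigma_L(\alpha',\beta')$ such that $x_v=0\Leftrightarrow x'_w=0$ and $y_v=0\Leftrightarrow y'_w=0$.*

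*Proof.* Consider the bilinear forms of finite rank which vanish on the kernel of the cup product on $X\otimes Y$. By (1.2), these correspond to the analogous forms for $L$.

By Lemma 1.3, they are the sums $\sum_{v\in S}c_vb_v$, with $S\subset\Sigma_K(\alpha,\beta)$ finite and all $c_v\ne0$. By Lemma 1.1(ii), the two radicals of such a sum consist of the classes vanishing on $S$, and they shrink strictly as $S$ grows. So the nonzero multiples of the $b_v$ are exactly the nonzero forms of this kind with maximal left radical. The radicals of $b_v$ determine $v$, and the assertion follows. ∎

For Theorem 1, we need to deduce (1.2) from the case of a single product.

**Lemma 1.5.** *Assume that $k=\mathbb F_p$, and that $p=2$ or $\gamma\ne1$. Then the kernel of the cup product on $X\otimes Y$ is spanned by the pure tensors it contains.*

*Proof.* For $p=2$, this follows from the isomorphism between Milnor's $K$-group of degree two modulo $2$ and $H^2(K,\mathbb F_2)$ ([Tate], Theorem 5.1).

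Assume $\gamma\neq1$, and let $\theta=\sum x_i\otimes y_i$ lie in the kernel. Let $Y_0$ be the span of the $y_i$, and set
$$X^v=\{x\in X:\ (x\cup y)_u=0\text{ for all }y\in Y_0\text{ and all primes }u\ne v\}.$$
We claim that $X^v\to H^1(K_v,\alpha)$ is surjective.

Let $F$ be as in the proof of Lemma 1.3, and let $E/F$ be cut out by $Y_0$. Let $S$ be a finite set containing $v$, the primes above $p\infty$, and the primes ramified in $E$. Let $T$ be the set of primes outside $S$ which split completely in $E$.

A class $z\in H^1(K,\omega\alpha^{-1})$ vanishing on $T$ vanishes on $G_E$, by Chebotarev's theorem. It therefore defines an equivariant map $\mathrm{Gal}(E/F)\to\mathbb F_p(\omega\alpha^{-1})$. Now $G_K$ acts on $\mathrm{Gal}(E/F)$ through $\beta\ne\omega\alpha^{-1}$, so $z=0$.

By duality for $S\cup T$, there is thus a class $x\in X$, unramified outside $S\cup T$, which is prescribed at $v$ and zero on $S\setminus\{v\}$. The classes in $Y_0$ vanish on $T$ and are unramified outside $S$. Hence $x\in X^v$, which proves the claim.

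Let $S_0$ be the finite set of primes at which some $x_i\cup y_i$ is nonzero. Write $x_i=x_i^0+\sum_{v\in S_0}x_i^v$, where $x_i^v\in X^v$ agrees with $x_i$ at $v$. Then $x_i^0\cup y_i=0$ by Lemma 1.1(i). Moreover, $\sum_ix_i^v\otimes y_i$ is killed by $b_v$, and on $X^v\otimes Y_0$ the cup product has the same kernel as $b_v$.

It remains to treat a single scalar-valued form $b$ on finite-dimensional spaces. Choose bases such that $b(e_i,f_j)=1$ for $i=j\le r$, and $b(e_i,f_j)=0$ otherwise. The kernel of $b$ is spanned by the $e_i\otimes f_j$ which it contains, together with the tensors $(e_1+e_i)\otimes(f_1-f_i)$ for $2\le i\le r$. ∎

### 1.3. Correspondence of primes

Let $\Delta\subset k^\times\times k^\times$ be a subgroup containing the image of $(\alpha,\beta)$. Let $(a,b)\in\Delta$ act on $U(k)$ by $(x,y,z)\mapsto(ax,by,abz)$. Put $\mathcal T=U(k)\rtimes\Delta$ and $Z=\{(0,0,z)\}$.

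A pair of cocycles $x,y$ is the same as a homomorphism $G_K\to\mathcal T/Z$ lifting $(\alpha,\beta)$. Up to sign, $x\cup y$ is the class of the pullback of the extension $\mathcal T\to\mathcal T/Z$. Thus $x\cup y=0$ if and only if this homomorphism lifts to $\mathcal T$.

For $\alpha=\beta=1$ we can take $\mathcal T=U(k)$. For $\psi:G_K\to\mu_q\subset k^\times$ with $q\ne p$, we can take $\mathcal T=J_q(k)$ if $(\alpha,\beta)=(\psi,1)$, and $\mathcal T=H_q(k)$ if $(\alpha,\beta)=(\psi,\psi^{-1})$.

**Lemma 1.6.** *Let $\tau:G_K^{\mathfrak V}\to G_L^{\mathfrak V}$ be an isomorphism. Let $(\alpha_i,\beta_i)$ be finitely many pairs of characters with the same product, whose groups $\mathcal T$ lie in $\mathfrak V$. Then $\tau$ identifies the corresponding first cohomology groups, and (1.2) holds for $x_i\in H^1(K,\alpha_i)$ and $y_i\in H^1(K,\beta_i)$.*

*Proof.* The characters and cocycles factor through $G_K^{\mathfrak V}$. Each $x_i\cup y_i$ is represented by a pro-$\mathfrak V$ extension of $G_K^{\mathfrak V}$. So is their sum, because a Baer sum is a quotient of a fibre product.

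Any homomorphism from $G_K$ to this extension factors through $G_K^{\mathfrak V}$. Hence the sum vanishes on $G_K$ if and only if it vanishes on $G_K^{\mathfrak V}$. The same holds for $L$. ∎

**Definition 1.7.** A *correspondence* for $\tau$ is a bijection $\phi$ between cofinite sets of finite primes of $K$ and $L$ such that the following hold for $v$ in its domain.

(a) For some prime $q$ independent of $v$, one has $\tau(D_{v,q})=D_{\phi(v),q}$.

(b) If $v\in P_p(K)$, then $\tau(D_{v,p})=D_{\phi(v),p}$.

(c) If $Nv\equiv1\bmod4$ and $Nv+1$ is squarefree, then $v$ and $\phi(v)$ have the same residue characteristic.

**Proposition 1.8.** *Every isomorphism $\tau:\mathrm{Gal}(K^\flat/K)\to\mathrm{Gal}(L^\flat/L)$ admits a correspondence.*

*Proof.* Every homomorphism from $G_K$ to $C_4$ or $U(\mathbb F_2)$ factors through $\mathrm{Gal}(K^\flat/K)$. For odd $p$, the same holds for $J_2(\mathbb F_p)$ and for the dihedral group of order $2p^2$. Thus $\tau$ identifies the cohomology groups used below, and preserves the vanishing of single cup products.

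*Step 1: $p=2$.* By Lemma 1.5, Proposition 1.4 applies to $\alpha=\beta=1$. The primes in $P_2$, namely the finite primes of odd norm, are those with $\dim D_{v,2}=2$. We obtain a bijection $\phi:P_2(K)\to P_2(L)$ with $\tau(D_{v,2})=D_{\phi(v),2}$. This gives (a), and (b) for $p=2$. By Lemma 1.2, $Nv\equiv1\bmod4$ if and only if $N\phi(v)\equiv1\bmod 4$.

*Step 2: $p$ odd.* Let $v\in P_2(K)$ satisfy $Nv\equiv\pm1\bmod p$. The characters $\psi:G_K\to\{\pm1\}\subset\mathbb F_p^\times$ with $\psi_v=\omega_v$ form a coset of the infinite group $D_{v,2}^\perp$. Let $\Psi$ be this coset, with the at most two characters satisfying $\psi=\omega$ or $\psi'=\omega$ removed.

For $\psi\in\Psi$, we have $v\in\Sigma_K(\psi,1)$. Lemma 1.5 and Proposition 1.4 give a finite prime $w$ of $L$ with
$$\tau(D_{v,p})=D_{w,p},\qquad \psi'_w=\omega_w .$$
The first equality shows that $w$ is independent of $\psi$. Every $\chi\in D_{v,2}^\perp$ is a quotient of two members of $\Psi$, so $\chi'_w=1$. Hence $D_{w,2}\subset D_{\phi(v),2}$, and $w=\phi(v)$. This proves (b).

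Since $\psi_v=1$ if and only if $\psi'_w=1$, we have $\omega_v=1$ if and only if $\omega_w=1$. Comparing dimensions in (1.1) now gives $w\nmid p$, and so $Nw\equiv Nv\bmod p$.

Proposition 1.4 also matches the kernels of localisation on $H^1(K,\psi)$ and $H^1(L,\psi')$. By Lemma 1.2, $p^2\mid Nv+1$ if and only if $p^2\mid Nw+1$.

*Step 3.* Apply Step 2 to both $\tau$ and $\tau^{-1}$. It shows that $Nv+1$ and $N\phi(v)+1$ have the same odd prime factors, and the same repeated odd prime factors. Under the hypothesis of (c), both numbers are $2$ modulo $4$ by Step 1. Hence $N\phi(v)=Nv$. ∎

**Proposition 1.9.** *If $\mathfrak V$ contains $J_q$ or $H_q$, then every isomorphism $\tau:G_K^{\mathfrak V}\to G_L^{\mathfrak V}$ admits a correspondence.*

*Proof.* The variety contains $U(\mathbb Z)$, hence all abelian groups and all $U(\mathbb F_p)$. Apply Lemma 1.6 and Proposition 1.4 with $\alpha=\beta=1$. Within $\Sigma_K(1,1)$, the set $P_p(K)$ is defined by $\dim D_{v,p}=2$. So for every $p$ there is a bijection
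$$\phi_p:P_p(K)\to P_p(L),\qquad\tau(D_{v,p})=D_{\phi_p(v),p}.$$
By Lemma 1.2, it preserves $\mathrm{ord}_p(Nv-1)$. We claim that
$$\tau(D_{v,q})=D_{\phi_p(v),q}\qquad(v\in P_p(K)).\tag{1.3}$$

We may assume $p\ne q$. Let $k$ be a residue field of $\mathbb Z[\zeta_q]$ of characteristic $p$. Let $\psi:G_K\to\mu_q\subset k^\times$ satisfy $\psi_v=1$, and put $w=\phi_p(v)$. By symmetry, it suffices to show that $\psi'_w=1$.

*Case 1: $J_q\in\mathfrak V$.* Apply Lemma 1.6 and Proposition 1.4 to $(\psi,1)$. The prime $v$ lies in $\Sigma_K(\psi,1)$. Its partner in $\Sigma_L(\psi',1)$ has decomposition group $\tau(D_{v,p})$ in $\Gamma_L/p$, so this partner is $w$. Hence $\psi'_w=\omega_w=1$.

*Case 2: $H_q\in\mathfrak V$.* Consider the subspace of $H^2(K,k)$ spanned by the products of types $(1,1)$ and $(\psi,\psi^{-1})$. Lemma 1.6 identifies it with the analogous subspace of $H^2(L,k)$. Transport $\mathrm{inv}_v$ along this identification, and extend it to a linear form $\lambda$ on $H^2(L,k)$.

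On products of type $(1,1)$, the form $\lambda$ has rank two. The set $\Sigma_L(1,1)$ contains every prime whose local invariant is nonzero. So by Lemma 1.3, $\lambda$ is a finite combination of local invariants. Comparing radicals shows that it is a multiple of $\mathrm{inv}_w$.

Since $\psi_v=1$, the map $\mathrm{inv}_v$ is nonzero on some product of type $(\psi,\psi^{-1})$. Therefore $H^1(L_w,\psi')\ne0$. As $w\nmid p$ and $\omega_w=1$, this group has dimension $\dim H^0(L_w,\psi')+\dim H^0(L_w,\psi'^{-1})$. Hence $\psi'_w=1$.

This proves (1.3). A finite prime is determined by $D_{v,q}$, so the $\phi_p$ agree on overlaps, and so do their inverses. They define a bijection $\phi$ between the primes of norm greater than $2$. It preserves $\mathrm{ord}_p(Nv-1)$ for every $p$, and therefore preserves $Nv$. ∎

**Proposition 1.10.** *Assume that $\mathfrak V$ contains $C_l\wr\mathbb Z$, and let $\tau:G_K^{\mathfrak V}\to G_L^{\mathfrak V}$ be an isomorphism. There is a bijection $\phi$ between the finite primes not above $l$ such that $\tau(D_v)=D_{\phi(v)}$. It is a correspondence.*

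*Proof.* Homomorphisms to $C_l\wr\mathbb Z$ separate the elements of $C_l\wr\mathbb Z^n$. So $\mathfrak V$ contains $C_l\wr A$ for every finite abelian group $A$. By the wreath product embedding of an extension, it contains every finite group whose derived subgroup is an elementary abelian $l$-group.

Hence $\tau$ identifies the $\Gamma_K$-module $M=H^1(K_1,\mathbb F_l)$ with its analogue for $L$. We recover the $D_v$ from this module.

We use that $D_v\simeq G_{K_v}^{\rm ab}$, and that $D_u\cap D_v=1$ for distinct finite primes $u,v$ ([Saïdi-Tamagawa], Propositions 1.1(i) and 1.3). The $\mathbb Z_l$-rank of $D_v$ is one if $v\nmid l$, and at least two if $v\mid l$.

Let $Z\subset\Gamma_K$ be a closed subgroup isomorphic to $\mathbb Z_l$, with fixed field $E$. Then $E$ is totally imaginary and contains $\mu_l$. We have $\mathrm{cd}\,Z=1$, and $H^2(K_1,\mathbb F_l)=0$ because $K_1$ contains all roots of unity. The Hochschild–Serre sequence gives $\Gamma_K$-isomorphisms
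$$H^1(Z,M)\simeq H^2(E,\mathbb F_l)\simeq\mathrm{Br}(E)[l]\otimes\omega^{-1}.$$

The local degree of $E/K$ at a finite prime $v$ is divisible by $l^\infty$, except when $v\nmid l$ and $Z\cap D_v\ne1$. There is at most one such exceptional prime, since nontrivial closed subgroups of $Z$ are open.

Take the direct limit, over the finite subextensions $F$ of $E/K$, of
$$0\to\mathrm{Br}(F)[l]\to\textstyle\bigoplus_u\mathrm{Br}(F_u)[l]\to\mathbb Z/l\to0 .$$
The transition maps multiply by the local degrees in the middle and by the global degree on the right. So $\mathrm{Br}(E)[l]=0$ if there is no exceptional prime.

If $v$ is exceptional, the local degrees in the transition maps above $v$ are eventually prime to $l$. They are also independent of the prime above $v$. Thus $\mathrm{Br}(E)[l]$ is the module of locally constant functions $\Gamma_K/ZD_v\to\mathbb F_l$.

Consequently, $H^1(Z,M)\ne0$ exactly when there is an exceptional prime $v$. In that case $ZD_v$ is the subgroup acting on $H^1(Z,M)$ by scalars. Applying this to the open subgroups of $Z$, we recover $D_v=\bigcap_nZ^{l^n}D_v$.

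Every finite $v\nmid l$ arises in this way, which gives $\phi$. Finally, the residue characteristic of $v$ is the unique $p$ for which $D_v$ has $\mathbb Z_p$-rank at least two. ∎

## §2. Proof of Theorem 1

We first show that a correspondence comes from a field isomorphism. The next lemma is the standard argument for squarefree shifted primes (cf. [Mirsky]).

**Lemma 2.1.** *Let $E/\mathbb Q$ be a finite Galois extension. The primes $r\equiv1\bmod4$ which split completely in $E$, and for which $r+1$ is squarefree, have positive lower density.*

*Proof.* Let $n$ be divisible by $4$ and by the primes ramified in $E$. We may assume $\mu_n\subset E$. A split prime $r$ then satisfies $r+1\equiv2\bmod n$, so $p^2\nmid r+1$ for $p\mid n$.

By Chebotarev's theorem, the split primes with $p^2\nmid r+1$ for all $p\le z$ have density
$$\frac1{[E:\mathbb Q]}\prod_{p\le z,\ p\nmid n}\Bigl(1-\frac1{p(p-1)}\Bigr).$$
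This is bounded below by a positive constant independent of $z$.

The number of primes $r\le x$ with $p^2\mid r+1$ for some $p>z$ is $O(x/(z\log x)+x^{3/4})$. Here we use the Brun–Titchmarsh inequality for $p\le x^{1/4}$, and the trivial bound for larger $p$. Take $z$ large. ∎

**Proposition 2.2.** *If $\tau$ admits a correspondence $\phi$, then a unique field isomorphism $\sigma:K\to L$ underlies $\tau$, and $\phi(v)=\sigma(v)$ for almost all $v$. Moreover, any isomorphism $K\to L$ is determined by its effect on the cyclic extensions of one prime degree.*

*Proof.* A nontrivial automorphism of $K$ moves some finite prime $v$, hence moves $D_{v,p}$ for every $p$. It therefore moves some cyclic extension of degree $p$. This proves the last assertion and uniqueness.

For existence, let $q$ be as in Definition 1.7(a), and put $X=\mathrm{Hom}(G_K,\mathbb F_q)$. Let $E/\mathbb Q$ be a finite Galois extension containing $KL$.

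*Step 1.* For an embedding $\iota:L\to E$ and $u\in\mathbb F_q^\times$, define
$$\delta_{\iota,u}:X\to\mathrm{Hom}(G_E,\mathbb F_q),\qquad\chi\mapsto\chi|_E-u\,\iota_*(\chi').$$
We show that one of these finitely many maps has finite rank.

Let $X_0\subset X$ be finite-dimensional. Let $\mathfrak P$ be a prime of $E$ above a sufficiently large prime $r$ as in Lemma 2.1. By Definition 1.7(c), $\phi(\mathfrak P|_K)=\iota^{-1}(\mathfrak P)$ for some $\iota$. All the completions involved equal $\mathbb Q_r$. So by Definition 1.7(a), the linear forms
$$\chi\mapsto\chi|_E(\mathrm{Frob}_{\mathfrak P}),\qquad\chi\mapsto\iota_*(\chi')(\mathrm{Frob}_{\mathfrak P})$$
on $X_0$ have the same kernel. They are therefore proportional, and $\delta_{\iota,u}(X_0)$ kills $\mathrm{Frob}_{\mathfrak P}$ for some $u$.

By Lemma 2.1 and Chebotarev's theorem, $\sum_{\iota,u}q^{-\dim\delta_{\iota,u}(X_0)}$ has a positive lower bound independent of $X_0$. Hence some $\delta_{\iota,u}$ has finite rank. Identify $L$ with $\iota(L)$, and let $X_1$ be the kernel of $\delta_{\iota,u}$.

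*Step 2.* A subspace of finite codimension in $X$ has finite annihilator in $\Gamma_K/q$. This annihilator meets $\bigoplus_vD_{v,q}$ inside the sum over a finite set of primes. Hence, for any two distinct finite primes outside that set, the subspace contains a character vanishing at exactly one of them.

Let $\mathfrak P$ lie above any sufficiently large prime number split completely in $E$. Let $v$ and $w$ be its restrictions to $K$ and $L$. For $\chi\in X_1$,
$$\chi_v=0\iff\chi'_w=0\iff\chi_{\phi^{-1}(w)}=0 .$$
So $\phi(\mathfrak P|_K)=\mathfrak P|_L$, and the same holds for all conjugates of $\mathfrak P$.

An element $g\in\mathrm{Gal}(E/\mathbb Q)$ fixes $K$ pointwise if and only if $(g\mathfrak P)|_K=\mathfrak P|_K$, and likewise for $L$. It follows that $K=L$.

Restriction from $K$ to $E$ has finite kernel on $X$. So $\chi=u\chi'$ on a subspace of finite codimension. Separating primes by this subspace gives $\phi(v)=v$ for almost all $v$.

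*Step 3.* Let $F/K$ be cyclic of prime degree $p$. By Definition 1.7(b), almost every prime in $P_p(K)$ splits in $F$ if and only if it splits in $F'$. Chebotarev's theorem gives $F(\mu_p)=F'(\mu_p)$. Since $[K(\mu_p):K]$ is prime to $p$, we get $F=F'$. Thus $\sigma=\iota^{-1}$ underlies $\tau$. ∎

Theorem 1(i) follows from Propositions 1.8 and 2.2.

*Proof of Theorem 1(ii).* Let $\Pi_K$ be the maximal quotient of $G_K$ of nilpotency class two. For the two fields in question, $\Pi_K\simeq\Pi_L$ by [Koymans-Pagano], Corollary 1.3. We show that, for quadratic $K\neq\mathbb Q(\sqrt{-1})$, the group $\mathrm{Gal}(K^{\langle3\rangle}/K)$ depends only on $\Pi_K$.

Let $i=(p,\psi)$ run over the pairs in which $\psi:\Gamma_K\to\overline{\mathbb Q}_p^\times$ is nontrivial of finite order prime to $p$, taken up to conjugacy over $\mathbb Q_p$. Let $F_i$ be the field cut out by $\psi$, and set
$$\Delta_i=\mathrm{Gal}(F_i/K),\qquad R_i=\mathbb Z_p[\psi]/p^2,\qquad A_i=\Gamma_{F_i}\otimes_{\mathbb Z[\Delta_i]}R_i .$$
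The corresponding extension of $K$ has group $A_i\rtimes\Delta_i$, since the orders are coprime. We obtain a homomorphism
$$\rho:G_K\to\mathcal G=\bigl(\textstyle\prod_iA_i\bigr)\rtimes\Pi_K .$$

*Step 1: $\rho$ is surjective.* Since $[A_i,\Delta_i]=A_i$, the kernel of $G_K\to\Pi_K$ maps onto each $A_i$. Its image in $\prod A_i$ is a closed $\Gamma_K$-submodule. Distinct $A_i$ have no simple subquotient in common, so this image is the whole product.

*Step 2: $\mathcal G$ determines $\mathrm{Gal}(K^{\langle3\rangle}/K)$.* It suffices to show that every finite quotient $Q$ of $G_K$ whose order has at most three prime factors factors through $\rho$. Such a group is solvable, and we may assume that it has a unique minimal normal subgroup. If $Q$ is nilpotent, it has class at most two.

Otherwise its Fitting subgroup $A$ has order $p$ or $p^2$ for some prime $p$, and $Q/A\neq1$ acts faithfully on $A$. If $|A|=p$, then $Q/A\subset\mathbb F_p^\times$. If $|A|=p^2$, then $Q/A$ has prime order different from $p$. In both cases $A$ is an indecomposable module, killed by $p^2$, over a cyclic group of order prime to $p$. So $G_K\to Q$ factors through some $A_i\rtimes\Delta_i$.

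*Step 3: $\Pi_K$ determines $\mathcal G$.* Write $R=R_i$. The Pontryagin dual of $A_i$ is a countable $R$-module, hence a direct sum of cyclic modules. So $A_i\simeq R^a\times(R/p)^b$. Here $a$ and $b$ are the dimensions of the image and cokernel of
$$\mathrm{Hom}_R(A_i,R)=H^1(K,R(\psi))\to H^1(K,(R/p)(\psi))=\mathrm{Hom}_R(A_i,R/p).$$

The degree $[K(\mu_{p^2}):K]$ is divisible by $p$, whereas $[F_i(\mu_p):K]$ is not. Hence infinitely many primes $v\nmid p$ split completely in $F_i(\mu_p)$ and satisfy $Nv\not\equiv1\bmod p^2$.

At such a prime, $K_v^\times/(K_v^\times)^{p^2}\simeq\mathbb Z/p^2\times\mathbb Z/p$. So the local analogue of the displayed map has one-dimensional image and cokernel. By Lemma 1.1(iii), both $a$ and $b$ are countably infinite. The index set and the actions depend only on $\Gamma_K=\Pi_K^{\rm ab}$, so $\Pi_K$ determines $\mathcal G$. ∎

## §3. Proof of Theorem 2

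The implication (ii)$\Rightarrow$(i) follows from Propositions 1.9, 1.10 and 2.2. For the rest of this section, assume that (ii) fails. We show that $G_K^{\mathfrak V}$ then splits as a direct product. The facts on coprime actions and $p$-solvable groups used below are in [Gorenstein], Chapters 5 and 6.

**Lemma 3.1.** *There is an integer $d$ such that the following hold for all finite $G\in\mathfrak V$.*

*(i) Every eigenvalue of an element of $G$ on an elementary abelian normal subgroup has order at most $d$.*

*(ii) For every prime $p>d$, the group $G$ has a normal Sylow $p$-subgroup.*

*Proof.* (i) Write $\mathbb Z\wr\mathbb Z=\mathbb Z[t^{\pm1}]\rtimes\langle t\rangle$. The kernel of its largest quotient in $\mathfrak V$ is an ideal $\mathfrak a\subset\mathbb Z[t^{\pm1}]$. Since $C_l\wr\mathbb Z\notin\mathfrak V$, we have $\mathfrak a\not\subset(l)$ for every prime $l$.

Any one nonzero element of $\mathfrak a$ is nonzero modulo almost all $l$. So there is a $d$ such that, for every $l$, the ideal $\mathfrak a$ contains a polynomial $f_l$ of degree at most $d$ which is nonzero modulo $l$.

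Let $M$ be an elementary abelian normal $l$-subgroup of $G$. Any $m\in M$ and $g\in G$ define a homomorphism $\mathbb Z\wr\mathbb Z\to G$, which must kill $\mathfrak a$. Hence $f_l(g^n)M=0$ for all $n$. All powers of an eigenvalue of $g$ are thus roots of $f_l$, so its order is at most $d$.

(ii) A proper variety contains only finitely many nonabelian finite simple groups, by [Jones] and the classification. Enlarge $d$ to exceed their orders. For $p>d$, the group $G$ is then $p$-solvable.

Let $\bar G$ be the quotient of $G$ by its largest normal $p$-subgroup. Let $N$ be the largest normal subgroup of $\bar G$ of order prime to $p$. By the Hall–Higman lemma, $N$ contains its centraliser.

Suppose that $g\in\bar G$ has order $p$. For each prime $l$, it normalises some Sylow $l$-subgroup of $N$. By (i), it acts trivially on the Frattini quotient of this subgroup, hence on the subgroup itself. So $g$ centralises $N$, a contradiction. ∎

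**Lemma 3.2.** *Let $G\in\mathfrak V$ be finite, $\Delta$ a subgroup of order prime to $p$, and $X,Y$ two $p$-subgroups normalised by $\Delta$. Assume that $X=[X,\Delta]$, and that $Z=[X,Y]$ is a nontrivial elementary abelian $p$-group centralised by $X$ and $Y$.*

*If $\Delta$ centralises $Y$ (resp. $Z$), then $\mathfrak V$ contains $J_q(k)$ (resp. $H_q(k)$) for some prime $q\le d$ and some residue field $k$ of $\mathbb Z[\zeta_q]$ of characteristic $p$.*

*Proof.* Let $V,W$ be the Frattini quotients of $X,Y$. The rule $xy=yx\,B(x,y)$ defines a nonzero equivariant bilinear map $B:V\times W\to Z$. Let $U(B)$ be $V\times W\times Z$ with the product
$$(v,w,z)(v_1,w_1,z_1)=(v+v_1,\ w+w_1,\ z+z_1+B(v,w_1)).$$
The elements $(yxz\delta,\ x\delta,\ y\delta,\ \delta)$, with $x\in X$, $y\in Y$, $z\in Z$, $\delta\in\Delta$, form a subgroup of $G^4$. Sending such an element to $((\bar x,\bar y,z),\delta)$ is a homomorphism onto $U(B)\rtimes\Delta$. So this group lies in $\mathfrak V$.

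Let $k_1$ be a finite field of characteristic $p$ containing the $|\Delta|$-th roots of unity, with basis $e_1,\dots,e_n$ over $\mathbb F_p$. The families $((v_i,w_j,z_{ij}),\delta)_{i,j}$ form a subgroup of $(U(B)\rtimes\Delta)^{n^2}$. Sending such a family to
$$\bigl((\textstyle\sum v_i\otimes e_i,\ \sum w_j\otimes e_j,\ \sum z_{ij}\otimes e_ie_j),\ \delta\bigr)$$
is a homomorphism onto $U(B\otimes k_1)\rtimes\Delta$. So this group also lies in $\mathfrak V$.

We have $V=[V,\Delta]$, and $\Delta$ is generated by elements of prime power order. Hence $V\otimes k_1$ is spanned by eigenvectors of such elements with eigenvalue different from $1$. Choose such an element $h$ and eigenvector $v$ with $B(v,\cdot)\ne0$. Replacing $h$ by a power, we may assume that the eigenvalue $\zeta$ has prime order $q$. By Lemma 3.1(i), $q\le d$.

Choose an $h$-eigenvector $w\in W\otimes k_1$ with $B(v,w)\ne0$. Its eigenvalue is $1$ (resp. $\zeta^{-1}$). Put $k=\mathbb F_p(\zeta)$. The subgroup $(kv\times kw\times kB(v,w))\rtimes\langle h\rangle$ maps onto $J_q(k)$ (resp. $H_q(k)$). ∎

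**Proposition 3.3.** *For all sufficiently large $p$, every pro-$\mathfrak V$ group is a direct product $C\times R$ of characteristic subgroups, where $C$ is pro-$p$ and $R$ has no quotient of order $p$.*

*Proof.* The group $J_q$ embeds in the product of the $J_q(k)$ over any infinite set of residue fields $k$, and likewise for $H_q$. So for each $q\le d$, only finitely many of these finite groups lie in $\mathfrak V$. Take $p>d$ so large that the conclusion of Lemma 3.2 cannot hold.

Let $G\in\mathfrak V$ be finite. By Lemma 3.1 and the Schur–Zassenhaus theorem, $G=P\rtimes\Delta$, where $P$ is the Sylow $p$-subgroup. Put $Q=[P,\Delta]$ and $C=C_P(\Delta)$. Then $Q$ is normal in $G$, $Q=[Q,\Delta]$, and $P=QC$.

Suppose that $[Q,C]\ne1$. This subgroup is normal in $G$. Choose a normal subgroup $N$ of $G$ such that $[Q,C]/N$ is a chief factor. This factor is elementary abelian and central in $P/N$. Lemma 3.2 then applies to the images of $Q$ and $C$ in $G/N$, a contradiction.

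Suppose that $Q\cap C\ne1$. Let $Q=Q_1\supset Q_2\supset\cdots$ be the lower central series. Then $\Delta$ has a nontrivial fixed element in some $Q_j/Q_{j+1}$. Here $j\ge2$, because $Q=[Q,\Delta]$.

By coprimality, there is a $\Delta$-stable subgroup $N$ of index $p$ in $Q_j$, containing $Q_{j+1}$, such that $\Delta$ acts trivially on $Q_j/N$. Lemma 3.2 applies to $Q/N$ and $Q_{j-1}/N$ in $Q\Delta/N$, again a contradiction.

Hence $G=C\times Q\Delta$. The second factor is generated by the elements of order prime to $p$. The first consists of the $p$-elements commuting with all of these. Surjections respect both factors, so the decomposition passes to the inverse limit. ∎

To finish, take a number field $K$ with an automorphism $\sigma\ne1$, and write $G_K^{\mathfrak V}=C\times R$ as in Proposition 3.3. Let $\tau$ act on $C$ through an extension of $\sigma$ to $\overline{\mathbb Q}$, and trivially on $R$.

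Then $\tau$ acts like $\sigma$ on the cyclic extensions of degree $p$, and trivially on those of any other prime degree. By the last assertion of Proposition 2.2, no field automorphism underlies $\tau$. So (i) fails, and Theorem 2 is proved. ∎

**Remark 3.4.** None of the groups in Theorem 2(ii) lies in the variety generated by another, as the following laws show.

- The law $[x,y]^q=1$ holds only in $C_q\wr\mathbb Z$.
- The law $[[x^q,y^q],z^q]=1$ holds only in $J_q$ and $H_q$.
- Of these two, only $J_q$ is metabelian, and only $H_q$ satisfies $[[x^q,y^q],z]=1$.

These groups therefore generate exactly the minimal varieties satisfying Theorem 2(i).

## §4. Proof of Theorem 3

Uniqueness for $m\ge2$ holds because $G_K^m$ has trivial centraliser in $\mathrm{Aut}(K_m)$ ([Saïdi-Tamagawa], Corollary 1.7). For existence, put $n=m$ in the first case and $n=m-1$ in the second.

*Step 1.* Let $F$ be a finite Galois subextension of $K_n/K$. Then $\tau$ restricts to an isomorphism $\mathrm{Gal}(\Omega_K/F)\to\mathrm{Gal}(\Omega_L/F')$. This restriction has a unique underlying isomorphism $\sigma_F:F\to F'$. In the first case we use Theorem 1(i). In the second we use Theorem 2 for the variety generated by $C_l\wr\mathbb Z$.

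For $g\in\mathrm{Gal}(\Omega_K/K)$, the map $\tau(g)\sigma_Fg^{-1}$ also underlies the restriction of $\tau$. By uniqueness, $\sigma_F$ is equivariant.

Let $E\supset F$ be another such extension. Equivariance gives $\sigma_E(F)=F'$. Let $p\nmid[E:K]$ be a prime, and let $M/F$ be cyclic of degree $p$. Then $\tilde\sigma_E(M)E'=M'E'$, and hence $\tilde\sigma_E(M)=M'$. The last assertion of Proposition 2.2 gives $\sigma_E|_F=\sigma_F$.

So the $\sigma_F$ glue to an isomorphism $K_n\to L_n$ inducing $\tau_n$. This settles the first case.

*Step 2.* In the second case, we may now assume that $K=L$, that all $\sigma_F$ are the identity, and that $\tau_{m-1}$ is the identity. By Propositions 1.10 and 2.2, $\tau$ fixes almost all decomposition groups in $\Gamma_F$. By Chebotarev's theorem, it fixes every open subgroup of $\Gamma_F$.

For every $a\geq1$, the induced automorphism of $\mathrm{Hom}(\Gamma_F,\mathbb Z/a)$ thus preserves all subgroups, and so is a scalar. It fixes a cyclotomic character of order $a$, because $m\geq 2$ implies that $\tau_1$ is the identity. Therefore $\tau$ acts trivially on $\Gamma_F$.

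*Step 3.* Let $\tilde K=K(\sqrt{-1})$, and take $F\supset\tilde K$. As $\tilde K$ is totally imaginary, $G_{\tilde K}$ has strict cohomological dimension two. This implies $H^1(\mathrm{Gal}(F/\tilde K),\Gamma_F)=0$ ([NSW], (10.2.3) and (3.6.4)). Hence $\tau$ acts on $\mathrm{Gal}(F^{\rm ab}/\tilde K)$ as conjugation by an element of $\Gamma_F$.

The union of the fields $F^{\rm ab}$ is $K_m$. By compactness, $\tau_m$ is inner on $N=\mathrm{Gal}(K_m/\tilde K)$. After composing with an inner automorphism, we may assume that it is the identity on $N$.

For $g\in G_K^m$, the element $g^{-1}\tau_m(g)$ then centralises $N$. This centraliser is trivial by [Saïdi-Tamagawa], Corollary 1.7, applied to the extension $K_{m-1}/\tilde K$. So $\tau_m$ is the identity, and Theorem 3 is proved. ∎
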